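# The susceptibility of the $Z$-invariant Ising model: a natural boundary in the periodic case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero-field susceptibility of Baxter's $Z$-invariant Ising model on an arbitrary periodic isoradial graph. We prove that, as a function of the complex temperature, it has a natural boundary passing through the critical point, and that it satisfies no algebraic differential equation. Both statements hold at high and at low temperature. For the square lattice, this proves Nickel's conjecture that the circle $|\sinh 2\beta|=1$ is a natural boundary.

## 1 Introduction

Fisher's correspondence turns the planar Ising model in zero field into a dimer model. Boutillier and de Tilière [BdT10] used it to compute the free energy and the Gibbs measure of the critical $Z$-invariant Ising model on periodic graphs. Their key point is that the spectral curve meets the unit torus at a single node. The non-critical model was treated in [BdTR19]. This paper asks how far such exact solutions can go. The first quantity involving a magnetic field that has resisted all attempts at a closed formula is the susceptibility, and we prove an obstruction to such a formula.

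Let $G$ be a $\mathbb Z^2$-periodic isoradial graph, and let $V_1$ be the vertex set of a fundamental domain. The $Z$-invariant coupling constants depend on an elliptic modulus $k$, or equivalently on its nome $q\in(-1,1)$. The model is critical at $q=0$, ordered for $q>0$ and disordered for $q<0$. The isotropic models on the square, triangular and honeycomb lattices, at all temperatures, are examples. The *susceptibility* is
$$\chi(q)=\frac1{|V_1|}\sum_{x\in V_1}\sum_{y\in V(G)}\big(\langle\sigma_x\sigma_y\rangle_q-\langle\sigma_x\rangle_q\langle\sigma_y\rangle_q\big),$$
where $\langle\cdot\rangle_q$ is the plus state.

**Theorem 1.** *Each of the two functions $\chi(q)$ and $\chi(-q)$, $0<q<1$, extends holomorphically to a domain in $\{\operatorname{Re}q>0\}$ containing a half-disc around every point of the segment $(-i,i)$. Neither can be continued across any point of this segment.*

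**Theorem 2.** *Neither function satisfies an equation $Q(q,\chi,\chi',\dots,\chi^{(m)})=0$ with $Q$ a non-zero polynomial. The same is true when the variable is $k^2$, or $\sinh 2J_e$ for an edge $e$.*

**Corollary 3.** *For the isotropic square lattice, set $s=\sinh2\beta$. The circle $|s|=1$ is a natural boundary of the high-temperature susceptibility and of the low-temperature susceptibility.*

Wu, McCoy, Tracy and Barouch [WMTB76] wrote the square lattice susceptibility as an infinite sum of multiple integrals. Guttmann and Enting [GE96] gave evidence for a natural boundary in the anisotropic model. Nickel [Nic99, Nic00] found singularities of the individual integrals which are dense in $|s|=1$, and conjectured Corollary 3. Orrick, Nickel, Guttmann and Perk [ONGP01] related these singularities to long-distance asymptotics and argued that they do not cancel. For the triangular and honeycomb lattices, see [CGNP11].

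Tracy and Widom proved that the individual low-temperature integrals have no other singularities on the circle [TW14]. They also proved that the sum of the correlations along one diagonal has a natural boundary [TW13]. The question answered by Theorem 2 is raised for the square lattice in [GJMP16]. To our knowledge, neither theorem was known for any lattice.

The main steps of the proof are:

1. Expand the two-point function on $G$ in form factors. We deduce this from the rectangular lattice through a Pfaffian identity going back to Au-Yang and Perk [AYP87].
2. Show that for imaginary $q$, the node of [BdT10] opens into a strictly convex oval on the unit torus. It follows that the $n$-th form factor is $O(r^{-n/2})$ at distance $r$. Hence only finitely many terms can affect a given number of derivatives.
3. Exclude cancellations by positivity. Up to a common phase and a smooth function, the real part of the boundary value of each term is a *non-negative* measure supported on *one side* of the point considered.

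**Outline of the paper**

- **Section 2:** Definition of the model and of the exponential functions.
- **Section 3:** Form factor expansion, Proposition 4.
- **Section 4:** The oval, and analytic continuation up to the imaginary axis, Proposition 9.
- **Section 5:** Boundary values, Proposition 10. Proofs of Theorems 1 and 2 and of Corollary 3.

## 2 The $Z$-invariant Ising model

### 2.1 Isoradial graphs

Every face of $G$ is inscribed in a unit circle whose center lies inside the face. Joining centers to vertices gives the *diamond graph* $G^\diamond$, a tiling of the plane by unit rhombi. Vertices of $G$ are called *primal* and centers are called *dual*. Each edge $e$ of $G$ is a diagonal of a rhombus, whose half-angle at the ends of $e$ is $\theta_e\in(0,\pi/2)$.

A path of $G^\diamond$ is *monotone* if its steps $e^{i\alpha}$ lie in an open half-circle. Any two vertices are joined by a monotone path [Ken02, BMS05].

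### 2.2 Exponential functions

Write $q=e^{-L}$ with $\operatorname{Re}L>0$. Let $\vartheta_2,\vartheta_3,\vartheta_4$ be the Jacobi theta constants, which are holomorphic and non-zero functions of $L$. Define
$$\mathsf e_\alpha(u)=\prod_{m\ge1\text{ odd}}\ \prod_\pm\frac{1-q^me^{\pm i(u-\alpha)}}{1+q^me^{\pm i(u-\alpha)}},\qquad h(w)=i\,\mathsf e_0(w-iL).\tag{1}$$
In terms of theta functions, $\mathsf e_0(u)=\vartheta_4(u/2)/\vartheta_3(u/2)$ and $h(w)=\vartheta_1(w/2)/\vartheta_2(w/2)$. For $|\operatorname{Im}u|<\operatorname{Re}L$,
$$\log\mathsf e_\alpha(u)=-2\sum_{j\ge1\text{ odd}}\frac{\cos j(u-\alpha)}{j\sinh jL}.\tag{2}$$

Both functions are $2\pi$-periodic and change sign under translation by $2iL$. On the torus $\Sigma=\mathbb C/(2\pi\mathbb Z+2iL\mathbb Z)$, the function $\mathsf e_\alpha$ has one zero, at $\alpha+iL$, and one pole, at $\alpha+\pi+iL$. Moreover $\mathsf e_{\alpha+\pi}(u)=\mathsf e_\alpha(u+\pi)=1/\mathsf e_\alpha(u)$.

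The function $h$ is odd, with its zero at $0$ and its pole at $\pi$, and $h(w)h(\pi-w)=1$. It depends only on $q^2$. When $q^2$ is real, $h$ is real on $\mathbb R$ and $h'(0)>0$. For an even number of points, we have the classical elliptic Pfaffian identity (see [PT81])
$$\operatorname{Pf}\big(h(w_j-w_i)\big)=\prod_{i<j}h(w_j-w_i).\tag{3}$$

For primal vertices $x,y$, let $\mathsf e_{xy}=\prod\mathsf e_\alpha$, the product being over the steps $e^{i\alpha}$ of a path of $G^\diamond$ from $x$ to $y$. It does not depend on the path and is meromorphic on $\Sigma$. Up to a change of variable, it is the massive exponential function used in [BdTR19].

For a period $X\in\mathbb Z^2$, we have $\mathsf e_{x,y+X}=\mathsf e_{xy}\,e^{\Phi_X}$ with
$$\Phi_X=\sum_\alpha n_\alpha(X)\log\mathsf e_\alpha .$$
Here $\alpha$ runs over the edge directions of $G^\diamond$ modulo $\pi$, and $n_\alpha(X)$ is the signed number of steps $e^{i\alpha}$ from $y$ to $y+X$. We extend $n_\alpha$ and $\Phi_X$ linearly to $X\in\mathbb R^2$.

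Given $X\ne0$, choose between $\alpha$ and $\alpha+\pi$ so that $n_\alpha(X)\ge0$, and call $\alpha$ *active* if $n_\alpha(X)>0$. The active angles lie in an open half-circle. For $X\in\mathbb Z^2$ this follows from the existence of a monotone path. Any other $X$ has the same active angles as some integer vector.

### 2.3 Coupling constants

Set $\kappa=\vartheta_4/\vartheta_3$. For $q\in(-1,1)$, the $Z$-invariant coupling constants [Bax78] are given by
$$\sinh2J_e=\operatorname{sc}\Big(\tfrac{2K(k)}{\pi}\theta_e\,\Big|\,k\Big)=\kappa^{-1}h(2\theta_e).$$
They satisfy the star-triangle relation. From (1),
$$\log\sinh2J_e=\log\tan\theta_e+4\sum_{j\text{ odd}}\frac{q^j-q^{2j}\cos2j\theta_e}{j(1-q^{2j})}.$$
Each summand is strictly increasing in $q$, hence so is $J_e$.

## 3 Form factor expansion

### 3.1 Contours and statement

Fix primal vertices $x,y$, and let $\alpha$ range over the angles of a monotone path from $x$ to $y$. The circle minus the points $\alpha+\pi$ has a component containing all the $\alpha$. A real number $\alpha_0$ is *allowed* if it lies in this component. For $x=y$, every $\alpha_0$ is allowed.

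A *contour* is an arc $\Gamma$ crossing the strip $|\operatorname{Im}u|<\operatorname{Re}L$ from $\alpha_0-iL$ to $\alpha_0+iL$, with $\alpha_0$ allowed, which is simple modulo $\pi$. It projects to a closed curve of $\Sigma$ disjoint from $\Gamma+\pi$. Define $f_0=1$ and
$$f_n(x,y)=\frac1{n!}\int_{\Gamma^n}\prod_{i<j}\big(-h(u_i-u_j)^2\big)\prod_{j}\mathsf e_{xy}(u_j)\,\nu(du_j),\qquad\nu(du)=\frac{h'(0)}{\pi i}\,du.\tag{4}$$

Homotopic simple arcs across an annulus are isotopic. Thus any two contours can be deformed into one another through contours, and the cycle $\Gamma^n$ meets no pole along the way. It follows that $f_n$ does not depend on $\Gamma$. Taking a straight segment shows that it is holomorphic in $\operatorname{Re}L>0$.

For even $n$, (3) gives $\prod_{i<j}h(u_i-u_j)^2=\det(h(u_i-u_j))$. Hadamard's inequality then yields
$$|f_n(x,y)|\le\frac1{\sqrt{n!}}\Big(C\int_\Gamma|\mathsf e_{xy}(u)|\,|du|\Big)^n,\tag{5}$$
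with $C$ locally uniform in $\Gamma$ and $L$. For odd $n$, the same bound follows by adding to the $u_j$ a fixed point outside $\Gamma\cup(\Gamma+\pi)$.

**Proposition 4.** *For $0<q<1$,*
$$\langle\sigma_x\sigma_y\rangle_q=\frac{\vartheta_2}{\vartheta_3}\sum_{n\text{ even}}f_n(x,y),\qquad\langle\sigma_x\sigma_y\rangle_{-q}=\frac{\vartheta_2}{\vartheta_4}\sum_{n\text{ odd}}f_n(x,y).\tag{6}$$

Expansions of this kind were obtained by vertex operator methods in [RM97]. We give a proof which starts from the rectangular lattice.

Fix one of the two regimes. For a list $A$ of an even number of angles in an open half-circle, let $\tau(A)$ be the corresponding right-hand side of (6), with $\mathsf e_{xy}$ replaced by $\prod_{\alpha\in A}\mathsf e_\alpha$. It is continuous in $A$ and $q$, and invariant under rotations of $A$.

### 3.2 The rectangular lattice

We use the following known result [WMTB76, PT81]; see also [Nic00] and, for a derivation of the form factors, [IL11]. Consider $\mathbb Z^2$ with non-critical horizontal and vertical couplings $J_1,J_2$. Put $s_j=\sinh2J_j$ and $c_j=\cosh2J_j$, and define $\gamma(t)>0$ by $s_1\cos t+s_2\cosh\gamma=c_1c_2$. Then for $b\ge0$, in both the free and the plus state,
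$$\langle\sigma_0\sigma_{(a,b)}\rangle=\big|1-(s_1s_2)^{-2}\big|^{1/4}\sum_n\frac{(s_1/s_2)^{n^2/2}}{n!}\int_{[-\pi,\pi]^n}\prod_{i<j}\frac{\sin^2\frac{t_i-t_j}2}{\sinh^2\frac{\gamma_i+\gamma_j}2}\prod_j\frac{e^{iat_j-b\gamma_j}\,dt_j}{2\pi\sinh\gamma_j},\tag{7}$$
where $\gamma_j=\gamma(t_j)$. The sum is over even $n$ if $s_1s_2>1$, and over odd $n$ if $s_1s_2<1$.

For the half-angles $\theta$ and $\pi/2-\theta$ at nome $\pm q$, we have $s_1s_2=\kappa^{\mp2}$. This gives the prefactors in (6). Onsager's uniformization reads $e^{it}=\mathsf e_{-\theta}(u)\mathsf e_\theta(u)$ and $e^{-\gamma}=\mathsf e_\theta(u)\mathsf e_{\pi-\theta}(u)$, with $u\in\frac\pi2+i[-L,L]$. Under it,
$$\frac{s_1}{s_2}\,\frac{\sin^2\frac{t-t'}2}{\sinh^2\frac{\gamma+\gamma'}2}=-h(u-u')^2,\qquad\sqrt{\frac{s_1}{s_2}}\,\frac{dt}{2\pi\sinh\gamma}=\nu(du).$$
Indeed, the two sides of the first identity have the same zeros and poles, are inverted by $u\mapsto u+\pi$, and are non-negative on the contour. The second identity follows by letting $u'\to u$.

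Taking $(a,b)=(0,0)$ and $(0,1)$ in (7) gives the two facts that we need:

- $\tau(\emptyset)=1$;
- $\tau(\alpha,\alpha')$ is the correlation between $x$ and $x+e^{i\alpha}+e^{i\alpha'}$ in the rectangular lattice whose rhombi have sides $e^{i\alpha},e^{i\alpha'}$.

### 3.3 Two Pfaffian identities

Let $A=(\alpha_1,\dots,\alpha_N)$ with $N$ even, and write $h_{lm}=h(\alpha_m-\alpha_l)$.

**Lemma 5.** $\ \tau(A)\prod_{l<m}h_{lm}=\operatorname{Pf}\big(h_{lm}\,\tau(\alpha_l,\alpha_m)\big)$.

*Proof.* For a complex measure $\mu$, let $\tau_\mu(A)$ be the sum over even $n$ of the integrals (4), with $\nu$ replaced by $\mu$. We claim that
$$\tau_\mu(A)\,\tau_\mu(\emptyset)^{N/2-1}\prod_{l<m}h_{lm}=\operatorname{Pf}\big(h_{lm}\,\tau_\mu(\alpha_l,\alpha_m)\big).\tag{8}$$
By Riemann sums and the Hadamard bound, we may assume that $\mu$ has finite support. Put $b_l=\alpha_l-iL$, so that $\mathsf e_{\alpha_l}(u)=-ih(u-b_l)$. Let $\mathbf E$ be the Gaussian functional on Grassmann variables with $\mathbf E[\psi_a\psi_{a'}]=\mathbf E[\xi_a\xi_{a'}]=h(a'-a)$ and $\mathbf E[\psi_a\xi_{a'}]=0$. Applying (3) to the points $(b,u)$ and to the points $u$ gives
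$$\tau_\mu(A)\prod_{l<m}h_{lm}=\mathbf E\Big[\psi_{b_1}\cdots\psi_{b_N}\exp\sum_u\mu(u)\psi_u\xi_u\Big].$$
Inserting the exponential of a quadratic form preserves Wick's rule, which proves (8). The case $\mu=\nu$ is the lemma at low temperature.

For the odd series, fix a generic point $v$ and take $\mu=-h(u-v)^{-2}\nu+t\delta_v$. Then $\tau_\mu(A)$ is affine in $t$. The coefficient of $t$ is $\prod_{\alpha\in A}\mathsf e_\alpha(v)$ times the odd series. Comparing the coefficients of $t^{N/2}$ in (8) gives the lemma at high temperature. $\square$

Now take a list of angles in $(-\pi/2,\pi/2)$, of even length. Each ordering $\varpi$ of the list defines a monotone path $p_0,p_1,\dots$ from a fixed dual vertex $p_0$. These paths fill a convex polygon $Z$, called a *zonogon*. Every rhombic tiling of $Z$ carries a $Z$-invariant Ising model with free boundary conditions.

Fix an ordering made of a prefix, then $A$, then a suffix, such that $x=p_a$ and $y=p_{a+N}$ are primal. Let $g(A)$ be the correlation between $x$ and $y$ in a tiling containing this path. Let $g_{lm}$ be the correlation between $x$ and $x+e^{i\alpha_l}+e^{i\alpha_m}$, defined in the same way after reordering $A$. The next proof shows that these numbers do not depend on the tilings.

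**Lemma 6** (cf. [AYP87])**.** *If the $\alpha_l$ are distinct, then $g(A)\prod_{l<m}h_{lm}=\operatorname{Pf}(h_{lm}\,g_{lm})$.*

*Proof.* Exchanging steps $j$ and $j+1$, of angles $\alpha<\alpha'$, sweeps a rhombus. On functions of the spins along the path, this rhombus acts, up to a scalar, as $e^{tU_j}$, where:

- if $p_j$ is dual, $U_j$ is multiplication by $\sigma_{p_{j-1}}\sigma_{p_{j+1}}$;
- if $p_j$ is primal, $U_j$ flips the spin at $p_j$.

Here $\sinh2t=\kappa^{-1}h(\alpha'-\alpha)$ in the first case and $\sinh 2t=\kappa\, h(\alpha'-\alpha)$ in the second, with $\kappa$ evaluated at the nome of the model. By the Jordan–Wigner transformation, $U_j=i\gamma_j\gamma_{j+1}$, where the $\gamma_j$ now denote anticommuting involutions. The constant function $\mathbf 1$ is their Fock vacuum.

Let $T_\varpi$ be the product of these operators from the lower boundary of $Z$ up to $\varpi$, and let $T$ be the product up to the upper boundary. Tilings of the swept region correspond to reduced words of a permutation. Any two reduced words are related by commutations and braid moves. By the star-triangle relation, $T_\varpi$ is therefore well defined up to a scalar.

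Put $\gamma_j^\varpi=T_\varpi^{-1}\gamma_jT_\varpi$ and $[O]=(\mathbf 1,TO\mathbf 1)/(\mathbf 1,T\mathbf 1)$. The functional $[\,\cdot\,]$ obeys Wick's rule. Since $\sigma_x\sigma_y=U_{a+1}U_{a+3}\cdots U_{a+N-1}$,
$$g(A)=i^{N/2}\big[\gamma^\varpi_{a+1}\cdots\gamma^\varpi_{a+N}\big].$$
The operator $\sigma_x\sigma_y$ commutes with $U_j$ for $j\ne a,a+N$. Hence $g(A)$ is unchanged by reordering the prefix, the suffix or $A$.

Suppose that $\varpi'$ is obtained from $\varpi$ by exchanging steps $j,j+1$, of angles $\alpha,\alpha'$ in either order. Then
$$\gamma_j^{\varpi'}=\cosh(2t)\,\gamma_j^\varpi+i\sinh(2t)\,\gamma_{j+1}^\varpi,$$
and the operators of index other than $j,j+1$ do not change. Let $\zeta_l$ be $\gamma^{\varpi'}_{a+1}$, where $\varpi'$ is any reordering of $A$ beginning with $\alpha_l$. Moving $\alpha_l$ to the front gives
$$\zeta_l\in d_l\,\gamma^\varpi_{a+l}+\operatorname{span}\big(\gamma^\varpi_{a+j}:1\le j<l\big),\qquad d_l=i^{\,l-1}\kappa^{-\mathbb 1_{\{l\text{ even}\}}}\prod_{j<l}h_{jl}.$$
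Using instead an ordering that begins with $\alpha_l,\alpha_m$ gives $\frac12[\zeta_l\zeta_m-\zeta_m\zeta_l]=\kappa^{-1}h_{lm}g_{lm}$. By the triangular change of basis and Wick's rule,
$$\kappa^{-N/2}\operatorname{Pf}(h_{lm}g_{lm})=i^{-N/2}g(A)\prod_ld_l=\kappa^{-N/2}g(A)\prod_{l<m}h_{lm}.\qquad\square$$

### 3.4 Proof of Proposition 4

We use Baxter's idea of adding rhombi far away [Bax78]. Let $A$ be the list of angles of a monotone path from $x$ to $y$, and let $B$ be a finite set of primal vertices containing $x$ and $y$.

Every finite simply connected part of a rhombic tiling of the plane can be completed to a tiled zonogon [dT07, proof of Proposition 1]. Choose such a zonogon $Z_0$ containing the path and all rhombi incident to $B$. By convexity of the tiles, the path extends to a monotone path across $Z_0$. Now perturb the angles slightly, so that those of $A$ become distinct.

Before and after the extended path, attach steps including $R$ copies of each angle of $A$, in such a way that both ends are dual. Let $Z_R$ be the zonogon of the resulting list. One of its tilings contains the perturbed $Z_0$. By Griffiths' inequalities,
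$$\langle\sigma_x\sigma_y\rangle^{\rm free}_B\le g(A)\le\langle\sigma_x\sigma_y\rangle^+_B,\tag{9}$$
where the two bounds are computed with the perturbed couplings.

For each pair $l,m$, we can reorder the prefix and the suffix so that the copies of $\alpha_l$ and $\alpha_m$ form one block. Then $g_{lm}$ is computed in a tiling containing a parallelogram of $(2R+1)^2$ identical rhombi centered on the edge in question. Griffiths' inequalities and Section 3.2 give $g_{lm}\to\tau(\alpha_l,\alpha_m)$ as $R\to\infty$. Lemmas 5 and 6 then give $g(A)\to\tau(A)$.

Hence (9) holds with $\tau(A)$ in the middle. Removing the perturbation and letting $B\uparrow V(G)$, we obtain
$$\langle\sigma_x\sigma_y\rangle^{\rm free}\le\tau(A)\le\langle\sigma_x\sigma_y\rangle^+ .$$
For couplings $\beta J$, the free and plus two-point functions agree for all but countably many $\beta$ [Leb77]. The couplings increase strictly with the nome. So the plus correlation at a given nome is at most the free correlation at any larger nome. Continuity of $\tau$ in the nome ends the proof. $\square$

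## 4 Analytic continuation to the imaginary axis

For $n\ge1$, $X\in\mathbb Z^2$ and a fixed $\eta\in\{0,\pi\}^2$, set
$$F_n(X)=\sum_{x,y\in V_1}f_n(x,y+X),\qquad\chi_n=\sum_{X\in\mathbb Z^2}e^{i\eta\cdot X}F_n(X).$$
The case $\eta\neq0$ is needed only for Corollary 3.

Fix $X_0\in\mathbb R^2\setminus\{0\}$. If $X$ is large and close in direction to $X_0$, then the active angles of $X_0$ occur in the monotone paths from $x$ to $y+X$. Therefore any $\alpha_0$ in, or close enough to, the shortest arc containing these angles is allowed for all such $X$ and all $x,y\in V_1$. We always take $\alpha_0$ different from the edge directions modulo $\pi$. The factors $\mathsf e_{xy}$, $x,y\in V_1$, are then bounded on $\Gamma$, and (5) reduces estimates on $F_n(X)$ to estimates on
$$H=\operatorname{Re}\Phi_X .$$

### 4.1 The oval

We use the variable $\Lambda=L+i\pi/2$, so that $q=ie^{-\Lambda}$. The segment $(0,i)$ corresponds to $\Lambda>0$, and the side $\operatorname{Re}q>0$ to $\operatorname{Im}\Lambda>0$. By (2),
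$$\log\mathsf e_\alpha(u)=-2i\sum_{j\text{ odd}}(-1)^{\frac{j-1}2}\,\frac{\cos j(u-\alpha)}{j\cosh j\Lambda}.\tag{10}$$
Thus $\Phi_X(u)=-iX\cdot p(u,\Lambda)$, where $p(u,\Lambda)\in\mathbb R^2$ for real $u$ and $\Lambda$, and $p(u+\pi,\Lambda)=-p(u,\Lambda)$.

For real $\Lambda$, we have $H(\bar u)=H(u+\pi)=-H(u)$. Since $2iL=\pi+2i\Lambda$ is a period of $H$, it follows that $H$ is symmetric with respect to the line $\operatorname{Im}u=\Lambda$.

**Lemma 7.** *Let $\Lambda>0$ and $X\in\mathbb R^2\setminus\{0\}$.*

1. *The function $X\cdot p(\cdot,\Lambda)$ has exactly two critical points on $\mathbb R/2\pi\mathbb Z$: a maximum $u_X$ and a minimum $u_X+\pi$. Both are non-degenerate. All other zeros of $\Phi_X'$ on $\Sigma$ lie on the circle $\operatorname{Im}u=\Lambda$.*
2. *We have $X\cdot\partial_\Lambda p(u_X,\Lambda)<0$.*

*Proof of Part 1.* Let $m$ be the number of active angles. The elliptic function $\Phi'_X$ has $2m$ simple poles, hence $2m$ zeros. On the circle $\operatorname{Im}u=\Lambda$, the function $H$ tends to $-\infty$ at $m$ consecutive points and to $+\infty$ at the $m$ opposite points. Its restriction to this circle thus has at least $2m-2$ critical points. By the symmetry, these are zeros of $\Phi_X'$. The two extrema of $X\cdot p$ on the real circle complete the count, so all zeros are simple.

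*Proof of Part 2.* Let $W$ be the bounded harmonic function in $|\operatorname{Im}u|<\Lambda$ equal to $X\cdot p(\operatorname{Re}u,\Lambda)$ on both boundary lines. Taking its outer normal derivative multiplies the $j$-th Fourier mode by $j\tanh j\Lambda$. By (10), this derivative equals $-X\cdot\partial_\Lambda p$. Hopf's lemma shows that it is positive at the maximum. $\square$

Since Part 1 holds for every $X$, the vectors $\partial_up$ and $\partial_u^2p$ are independent. Hence $p(\cdot,\Lambda)$ is a strictly convex oval, and $X\mapsto u_X$ is a bijection from directions to $\mathbb R/2\pi\mathbb Z$. By Part 2, the map $(u,\Lambda)\mapsto p$ is a local diffeomorphism, and the ovals shrink strictly as $\Lambda$ increases.

**Lemma 8.** *Let $\Lambda>0$ and $X\ne0$. There is a smooth contour $\Gamma$, with $\alpha_0$ arbitrarily close to an active angle, with the following properties. It meets the real axis only at $u_X$, in the direction $e^{i\pi/4}$. At all its other points, $H<0$ and $\Phi_X'\neq0$.*

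*Proof.* Near the real axis, $H(a+iv)=v\,X\cdot\partial_up(a,\Lambda)+O(v^3)$. So $H<0$ just above the interval $(u_X,u_X+\pi)$. Let $\mathcal N$ be the corresponding component of $\{H<0\}$ in the cylinder $\{0<\operatorname{Im}u<\Lambda\}/2\pi\mathbb Z$.

By the minimum principle and the symmetry with respect to the upper boundary, the closure of $\mathcal N$ contains a point $\alpha+iL$ where $H=-\infty$. Thus $\mathcal N$ contains a half-disc around this point. The set $\mathcal N+\pi$ is disjoint from $\mathcal N$ and also joins the two boundaries of the cylinder. Therefore $\mathcal N$ lifts injectively to the strip.

In this lift, choose simple arcs from $u_X$ and from $u_X+\pi$ to a point $\alpha_0+iL$ near $\alpha+iL$. Let them start in the directions $e^{i\pi/4}$ and $e^{3i\pi/4}$, and end vertically. The map $u\mapsto\bar u-\pi$ preserves $H$ and sends the second arc to an arc from $u_X$ to $\alpha_0-iL$. Let $\Gamma$ be the union of this image and the first arc. It is simple modulo $\pi$ because $H(u+\pi)=-H(u)$. Lemma 7 gives the assertion about $\Phi'_X$. $\square$

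### 4.2 Convergence of the series

Let $\mathsf s(X,\Lambda)=X\cdot p(u_X,\Lambda)$ be the support function of the oval. Being a non-degenerate critical value, it extends holomorphically in $\Lambda$ near the positive axis.

**Proposition 9.**

1. *The series $\sum_{n\ge1}\sum_X|F_n(X)|$ converges locally uniformly in a neighborhood of $\{0<q<1\}$, and in a half-disc $\{|q|<q_1,\ \operatorname{Re}q>0\}$.*
2. *Every $\Lambda_0>0$ is the center of a disc on which, for $X\neq0$,*
$$F_n(X)=e^{-in\mathsf s(X,\Lambda)}\,b_n(X,\Lambda),\qquad|b_n(X,\Lambda)|\le\frac{C^n}{\sqrt{n!}}\,|X|^{-n/2},$$
*with $b_n$ holomorphic in $\Lambda$.*

*Proof of Part 1.* It suffices to find, for each $q$ and each direction, a contour on which $H<0$. This inequality persists for nearby parameters, so (5) and compactness give $|F_n(X)|\le C^ne^{-cn|X|}/\sqrt{n!}$.

Normalize $X$ by $\sum n_\alpha=1$, and take $\alpha_0$ near the midpoint of the shortest arc containing the active angles. There are finitely many possible sets of active angles. So $|\alpha-\alpha_0|\le\pi/2-\delta$ for all active $\alpha$, with $\delta>0$ independent of $X$.

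For real $q$, use the vertical segment. On it, every factor of (1) has the form $(1-\zeta)/(1+\zeta)$ with $\operatorname{Re}\zeta>0$, and hence has modulus less than one.

For small $q$, write $L=\lambda-i\varphi$ with $\lambda$ large and $|\varphi|<\pi/2$. Put $\sum n_\alpha e^{i\alpha}=\varrho e^{i\xi}$. Then $\varrho\ge\sin\delta$ and $|\xi-\alpha_0|\le\pi/2-\delta$. We build the contour from two kinds of pieces, choosing first a large constant $R$ and then $\lambda$.

*Middle piece.* Write $1/\sinh L=A+iB$, and for $|v|\le\lambda-R$ take
$$u=\xi+\arg(A\cosh v+iB\sinh v)+iv.$$
Set $M=e^{-\lambda}(\cos\varphi\cosh v+\sinh|v|)$. The term $j=1$ of (2) contributes to $H$ the amount
$$-2\varrho\,(A^2\cosh^2v+B^2\sinh^2v)^{1/2}\le-cM.$$
For odd $j$ we have $|\cos j\varphi|\le j\cos\varphi$, so the terms $j\ge3$ contribute $O(e^{-2R}M)$. Hence $H<0$ on this piece when $R$ is large. Its ends have real parts $\xi\pm\varphi+o(1)$ as $\lambda\to\infty$, uniformly in $\varphi$.

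*End pieces.* From the upper end, move horizontally to real part $\alpha_0+\varphi$, then vertically to $\alpha_0+iL$. On these two segments,
$$\mathsf e_\alpha=\frac{1-\zeta_\alpha}{1+\zeta_\alpha}\,(1+o(1)),\qquad\zeta_\alpha=qe^{-i(u-\alpha)}.$$
On the horizontal segment, this gives
$$H=-2\varrho e^{-R}\cos(\operatorname{Re}u-\varphi-\xi)+O(e^{-3R})+o(1)<0.$$
On the vertical segment, $\operatorname{Re}\zeta_\alpha\ge e^{-R}\sin\delta$ for all active $\alpha$, so again $H<0$. The lower end is treated in the same way, using $qe^{i(u-\alpha)}$.

The resulting arc is a graph over $v$, apart from two horizontal segments of length less than $\pi$. It is therefore a contour.

*Proof of Part 2.* Fix a direction $X_0$ and take the contour of Lemma 8 at $(X_0,\Lambda_0)$. For nearby directions $X$ and nearby complex $\Lambda$, deform it slightly so that it passes through the critical point $u_X$. Since this point is non-degenerate, along the deformed contour we have
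$$\operatorname{Re}\big(\Phi_X(u)-\Phi_X(u_X)\big)\le-c|X|\,|u-u_X|^2 .$$
Now apply (5), and cover the circle of directions by finitely many such neighborhoods. The finitely many small $X$ are absorbed in the constant. $\square$

Part 1 shows that the terms $n\ge1$ of (6) tend to zero at large distance. The plus state is mixing, so $\langle\sigma_x\rangle\langle\sigma_y\rangle$ equals $\vartheta_2/\vartheta_3$ at low temperature and $0$ at high temperature. Therefore, with $\eta=0$,
$$\chi(q)=\frac{\vartheta_2}{|V_1|\vartheta_3}\sum_{n\ge2\text{ even}}\chi_n,\qquad\chi(-q)=\frac{\vartheta_2}{|V_1|\vartheta_4}\sum_{n\text{ odd}}\chi_n.\tag{11}$$

On a small half-disc $\{|\Lambda-\Lambda_0|<\epsilon,\ \operatorname{Im}\Lambda\ge0\}$, Lemma 7 gives $\operatorname{Im}\mathsf s\le-c|X|\operatorname{Im}\Lambda$ and $|\partial_\Lambda\mathsf s|\ge c|X|$. Part 2 and Cauchy's estimates for $b_n$ then give
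$$|\partial_\Lambda^\ell F_n(X)|\le C_\ell\,\frac{n^\ell C^n}{\sqrt{n!}}\,|X|^{\ell-n/2}\,e^{-cn|X|\operatorname{Im}\Lambda}.\tag{12}$$
So the series (11) converge in the open half-disc. Together with Part 1 and complex conjugation, this proves the first assertion of Theorem 1. The estimate (12) also shows that
$$\sum_{n>2\ell+4}\chi_n\ \text{ is of class }C^\ell\text{ up to the real axis,}\tag{13}$$
whether the sum is taken over even or over odd $n$.

## 5 Boundary values and proof of the main results

### 5.1 Positivity of the singular parts

Fix a primal vertex $o$, and define
$$S(u_1,\dots,u_n)=\sum_{y\in V_1}\prod_j\mathsf e_{oy}(u_j).$$
A point $r\in\mathbb R/2\pi\mathbb Z$ is an *$n$-resonance* at $\Lambda_0$ if
$$n\,p(r,\Lambda_0)\in\eta+2\pi\mathbb Z^2.$$
It is *visible* if moreover $S(r,\dots,r)\ne0$. The $n$-resonances at $\Lambda_0$ form a finite set, invariant under $r\mapsto r+\pi$. Since the ovals are strictly nested, the values of $\Lambda_0$ having an $n$-resonance form a locally finite subset of $(0,\infty)$. For the square lattice, these values correspond to Nickel's singularities.

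**Proposition 10.** *Let $n\ge1$ and $\Lambda_0>0$. Near $\Lambda_0$, the function $\chi_n$ has a boundary value on the real axis in the sense of distributions, with the following properties.*

1. *If there is no $n$-resonance at $\Lambda_0$, the boundary value is smooth.*
2. *In general, $\operatorname{Re}(i^{n^2}\chi_n)$ is the sum of a smooth function and of a non-negative measure $\mu_n$ supported in $\{\Lambda\le\Lambda_0\}$.*
3. *If there is a visible $n$-resonance at $\Lambda_0$, then $\mu_n([\Lambda_0-\delta,\Lambda_0])\ge c\,\delta^{n^2-1}$ for small $\delta>0$.*

*Proof.* Integrate $F_n(X)$, evaluated at $\Lambda+i\epsilon$, against a test function of $\Lambda$. By Proposition 9 and integration by parts in $\Lambda$, the result decays faster than any power of $|X|$, uniformly for small $\epsilon\ge0$. So the boundary value exists and equals $\sum_Xe^{i\eta\cdot X}F_n(X)$.

From now on, $\Lambda$ is real and close to $\Lambda_0$. A function of $(X,\Lambda)$ is called *negligible* if it and all its $\Lambda$-derivatives decay faster than any power of $|X|$.

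*Step 1: reduction to real integrals.* For $u\in\mathbb R^n$, put
$$P(u,\Lambda)=\sum_jp(u_j,\Lambda),\qquad a(u,\Lambda)=\frac{h'(0)^n}{\pi^n\,n!}\,|S(u)|^2\prod_{i<j}h(u_i-u_j)^2\ \ge0 .$$
For a smooth function $\omega$ supported in a short interval, put
$$I[\omega](X)=\int_{\mathbb R^n}a(u,\Lambda)\,e^{-iX\cdot P(u,\Lambda)}\prod_j\omega(u_j)\,du_j .$$
Fix a direction $X_0$, and let $u_0=u_{X_0}$ at $\Lambda_0$. Let $\omega$ be real, equal to $1$ near $u_0$, with small enough support. We claim that for $X$ in a narrow cone around $X_0$,
$$i^{n^2}F_n(X)=I[\omega](X)+\text{negligible}.\tag{14}$$

To see this, flatten the contour of Lemma 8 near $u_0$ so that it contains the support of $\omega$. Keep it smooth, in the closed lower half-plane to the left of $u_0$ and in the closed upper half-plane to the right. Near the real axis and away from the critical points, $H$ is $\operatorname{Im}u$ times a non-vanishing function. Hence $H\le0$ on this contour for all nearby directions and nearby real $\Lambda$, when the contour is moved smoothly with $\Lambda$ and its real segment is kept fixed.

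In each variable of (4), write $1=\omega+(1-\omega)$. On the support of $1-\omega$ we have $|\Phi_X'|\ge c|X|$. Repeated integration by parts along the closed curve shows that every term containing a factor $1-\omega$ is negligible.

In the remaining term, all $u_j$ are real and $|\mathsf e_{oy}(u_j)|=1$. Thus $\sum_{x,y\in V_1}\prod_j\mathsf e_{xy}(u_j)=|S(u)|^2$. The constant phase in (4) is $(-1)^{n(n-1)/2}i^{-n}=i^{-n^2}$. This proves (14).

Set $\tilde\omega=\omega(\cdot-\pi)$. Shifting all $u_j$ by $\pi$ preserves $a$ and changes the sign of $P$. Therefore
$$\operatorname{Re}I[\omega]=\tfrac12\big(I[\omega]+I[\tilde\omega]\big).\tag{15}$$

*Step 2: non-resonant directions.* Suppose that $u_0$ is not a resonance. If the support of $\omega$ is small enough, then $P$ avoids $\eta+2\pi\mathbb Z^2$ on $(\operatorname{supp}\omega)^n$ and on $(\operatorname{supp}\tilde\omega)^n$. Let $\psi$ be smooth, supported in a narrow cone around $X_0$, and homogeneous of degree $0$ for $|X|\ge1$. We claim that
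$$\sum_X\psi(X)\,e^{i\eta\cdot X}I[\omega_1](X)\tag{16}$$
is smooth in $\Lambda$, for any smooth $\omega_1$ supported in $\operatorname{supp}\omega$ or in $\operatorname{supp}\tilde\omega$.

Indeed, $|X\cdot\partial_\Lambda P|\ge c|X|$ on these supports, so the sum converges rapidly after testing in $\Lambda$. The function $e^{iX\cdot(\eta-P)}$ is an eigenfunction of the discrete Laplacian $\Delta$ of $\mathbb Z^2$, and its eigenvalue is smooth and non-zero. Summing by parts $m$ times divides the integrand by the $m$-th power of this eigenvalue, and replaces $\psi$ by $\Delta^m\psi=O(|X|^{-2m})$. As $m$ is arbitrary, the claim follows.

A partition of unity on the circle of directions and (14) now prove Part 1.

*Step 3: resonant directions.* For each $n$-resonance $r$, choose a smooth $\omega_r\ge0$ equal to $1$ near $r$. Take the supports small and disjoint, with $\omega_{r+\pi}=\tilde\omega_r$. Consider
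$$D(X)=\operatorname{Re}\big(i^{n^2}F_n(X)\big)-\tfrac12\sum_rI[\omega_r](X).$$
Let $X_0$, $u_0$ and $\omega$ be as in Step 1. For $X$ in a narrow cone around $X_0$, the only critical points of $X\cdot p$ lie near $u_0$ and $u_0+\pi$. Integration by parts gives
$$I[\omega_r]=I[\omega_r\omega]+I[\omega_r\tilde\omega]+\text{negligible}.$$

If $u_0$ is a resonance, take $\omega$ supported where $\omega_{u_0}=1$. Then (14) and (15) show that $D$ is negligible in the cone. If $u_0$ is not a resonance, then $D$ is, up to a negligible term, a combination of integrals covered by (16). Hence $\sum_Xe^{i\eta\cdot X}D(X)$ is smooth. It remains to study
$$\mu_n=\tfrac12\sum_r\sum_{X\in\mathbb Z^2}e^{i\eta\cdot X}I[\omega_r](X).$$

*Step 4: positivity.* At the point $(r,\dots,r,\Lambda_0)$ we have
$$dP=\partial_up\,\textstyle\sum_jdu_j+n\,\partial_\Lambda p\,d\Lambda .$$
By Lemma 7, $P$ is a submersion near this point. So
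$$\mathcal M_r=\{(u,\Lambda):P(u,\Lambda)=n\,p(r,\Lambda_0)\}$$
is locally a manifold of dimension $n-1$. Its tangent space at the point is $\{\sum du_j=0,\ d\Lambda=0\}$.

For a test function $\rho$, the image under $P$ of the measure $\rho(\Lambda)\,a\prod_j\omega_r(u_j)\,du\,d\Lambda$ has a smooth density. The only point of $\eta+2\pi\mathbb Z^2$ that can lie in its support is $np(r,\Lambda_0)$. Poisson summation gives
$$\int\rho\,d\mu_n=2\pi^2\sum_r\int_{\mathcal M_r}\rho(\Lambda)\,a(u,\Lambda)\prod_j\omega_r(u_j)\;dm_r ,$$
where $m_r$ is the coarea measure, which has a smooth positive density. Thus $\mu_n$ is a non-negative measure.

On $\mathcal M_r$, the point $p(r,\Lambda_0)$ is an average of points of the oval with parameter $\Lambda$. The ovals are convex and shrink strictly, so this forces $\Lambda\le\Lambda_0$. This proves Part 2.

If $r$ is visible, then $a\ge c\prod_{i<j}(u_i-u_j)^2$ near $(r,\dots,r,\Lambda_0)$. This polynomial is homogeneous of degree $n(n-1)$ and does not vanish identically on the tangent space. Its integral over a ball of radius $\delta$ in $\mathcal M_r$ is therefore at least $c\,\delta^{n(n-1)+n-1}$. This proves Part 3. $\square$

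### 5.2 Proof of Theorem 1

**Lemma 11.** *Let $\eta=0$ and fix a parity. The values of $\Lambda$ having a visible $n$-resonance, for some $n$ of that parity, are dense in $(0,\infty)$.*

We first show how the lemma implies Theorem 1. Fix a parity, and suppose that $\Lambda_0$ has a visible $n_0$-resonance, with $n_0$ of that parity. Suppose also that the corresponding function in (11) extends holomorphically across $\Lambda_0$. The prefactor is holomorphic and non-zero, so $\sum_n\chi_n$ extends as well.

The phase $i^{n^2}$ depends only on the parity of $n$. Put $\ell=n_0^2$, and let
$$\mu=\sum_{n\le2\ell+4}\mu_n,$$
the sum being over $n$ of the given parity. By (13) and Part 2 of Proposition 10, $\mu$ has a density of class $C^\ell$ near $\Lambda_0$. This density vanishes for $\Lambda>\Lambda_0$, so $\mu([\Lambda_0-\delta,\Lambda_0])=O(\delta^{\ell+1})$.

On the other hand, all the $\mu_n$ are non-negative. By Part 3,
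$$\mu([\Lambda_0-\delta,\Lambda_0])\ge\mu_{n_0}([\Lambda_0-\delta,\Lambda_0])\ge c\,\delta^{\ell-1},$$
which is a contradiction.

By Lemma 11, singular points are thus dense in $(0,i)$, and by conjugation in $(-i,i)$. They form a closed set, so they fill the segment. $\square$

*Proof of Lemma 11.* By (10), $\mathsf e_{oy}(u)=e^{-ip_y(u,\Lambda)}$ with $p_y$ real-analytic and real-valued. The vector $v=(p,(p_y)_{y\in V_1})$ changes sign under $u\mapsto u+\pi$. So for an integer vector $c$, the function $c\cdot v$ is either identically zero or non-constant. Consequently, for almost every $(u_0,\Lambda_0)$, the value $v_0=v(u_0,\Lambda_0)$ has the following property: for every integer vector $c$, if $c\cdot v_0\in\pi\mathbb Q$ then $c\cdot v_0=0$.

By Kronecker's theorem, the multiples of $v_0$ and those of $2v_0$ then have the same closure modulo $2\pi$. Hence $nv_0\to0$ modulo $2\pi$ along a sequence $n\to\infty$ of the prescribed parity.

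Since $p$ is a local diffeomorphism, we can find $(r,\Lambda)$ at distance $o(1/n)$ from $(u_0,\Lambda_0)$ such that $np(r,\Lambda)\in2\pi\mathbb Z^2$. At this point, $np_y(r,\Lambda)\to0$ modulo $2\pi$ for every $y$. Thus $S(r,\dots,r)\to|V_1|$, and the resonance is visible for large $n$. $\square$

### 5.3 Proof of Theorem 2

Write $\chi$ for either of the two functions, in the variable $\Lambda$. Each variable in the statement is a non-constant holomorphic function on $\operatorname{Re}\Lambda>0$. It is therefore enough to exclude an equation $Q(\Lambda,\chi,\dots,\chi^{(m)})=0$, where $Q\neq0$ is a polynomial in $y_0,\dots,y_m$ with coefficients holomorphic on this half-plane.

Suppose that such an equation exists. Choose $Q$ of minimal total degree, and let $y_m$ be the last variable that occurs in it. By minimality, the function
$$Q_1=\frac{\partial Q}{\partial y_m}(\Lambda,\chi,\dots,\chi^{(m)})$$
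is not identically zero.

Choose an interval $\mathcal I\subset(0,\infty)$ without $n$-resonances for $n\le2m+4$. For these $n$, the function $\chi_n$ grows at most polynomially in $1/\operatorname{Im}\Lambda$ by (12), and has a smooth boundary value on $\mathcal I$ by Proposition 10. It is then smooth up to $\mathcal I$. Indeed, locally it differs from the Cauchy transform of its truncated boundary value by a function holomorphic across $\mathcal I$. Together with (13), this shows that $\chi,\dots,\chi^{(m)}$ extend continuously to $\mathcal I$.

By the reflection principle, $Q_1$ cannot vanish on all of $\mathcal I$. Pick $\Lambda_1\in\mathcal I$ where it is non-zero. Near $\Lambda_1$, the implicit function theorem rewrites the equation as
$$\chi^{(m)}=\mathcal R(\Lambda,\chi,\dots,\chi^{(m-1)}),$$
with $\mathcal R$ holomorphic near the limiting values of its arguments. If $m=0$, this already continues $\chi$ across $\Lambda_1$. If $m\geq 1$, Cauchy's existence theorem continues $\chi$ to a disc of fixed radius around every point of the half-disc close enough to $\Lambda_1$. In both cases we contradict Theorem 1. $\square$

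### 5.4 Proof of Corollary 3

When $s+s^{-1}\notin[-2,2]$, the function $\gamma(t)$ in (7) can be chosen with positive real part. Hadamard's inequality and the symmetries of the lattice then show that the two susceptibilities are holomorphic in $|s|>1$ and $|s|<1$ respectively; see also [TW14].

Here $\theta_e=\pi/4$. So $s=\kappa^{-1}$ at low temperature and $s=\kappa$ at high temperature, where $\kappa=\mathsf e_0(0)$ is evaluated at $q\in(0,1)$. By (10),
$$\log\kappa^{-1}=2i\sum_{j\text{ odd}}\frac{(-1)^{(j-1)/2}}{j\cosh j\Lambda}.$$
As $\Lambda$ decreases from $\infty$ to $0$, this goes from $0$ to $i\pi/2$. Its derivative does not vanish, by Lemma 7 applied to a diagonal direction, which has a single active angle. Near $q=0$ we have $\log\kappa^{-1}=4q+O(q^3)$.

Thus $q\mapsto s$ is conformal along $(-i,i)$ and maps this segment onto the right half of the unit circle. It sends the side $\operatorname{Re}q>0$ to the side on which the susceptibility is defined. By Theorem 1, the right half of the circle is a natural boundary.

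For the left half, we replace $s$ by $-s$. The low-temperature susceptibility is a power series in $e^{-4\beta}$, hence is even in $s$. At high temperature, flipping the spins of one sublattice shows that the replacement amounts to taking $\eta=(\pi,\pi)$ in (11).

In that case $|V_1|=1$, so every resonance is visible. Resonances of odd order occur for a dense set of $\Lambda$, because the points of $(\eta+2\pi\mathbb Z^2)/n$, $n$ odd, are dense in $\mathbb R^2$. The argument of Section 5.2 then applies without change. $\square$

**Remark.** For a general graph $G$, Theorem 1 identifies one arc of the boundary of the domain of $\chi$, and we do not determine the whole domain. Periodic couplings that are not $Z$-invariant are not covered. The proof uses the fact that the spectral curve contains an oval on the unit torus along a whole arc of complex temperatures.
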